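\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\veff}{\mathrm{SH}^{\mathrm{veff}}}
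\newcommand{\bpi}{\bm{\pi}}

\begin{document}

\title[Counting stably free modules]{Counting stably free modules and stably trivial symplectic torsors in Mohan Kumar's range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$, we classify the stably free modules of rank $n$ on smooth affine varieties of dimension $n+2$ over an algebraically closed field $k$ of characteristic $0$, and of dimension $n+1$ over $k(T)$. They correspond to the elements of the cokernel of a Chern class on $\K_1$, a group annihilated by $n!$. Every finite abelian group annihilated by $n!$ occurs, already for an open subset of affine space. Over $\mathbb{C}$ the group can be infinite. For odd $n$, the same statements hold for stably trivial $\Sp_{n-1}$-torsors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the following examples. The modules were found by Mohan Kumar \cite{MK}, and the symplectic statement is \cite[Theorem 1.2]{We}.

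\begin{theorem}[Mohan Kumar, Wendt]\label{thm:old}
Let $k$ be algebraically closed and $p$ a prime. Non-free stably free modules of rank $p$ exist on suitable smooth affine varieties of dimension $p+1$ over $k(T)$, and of dimension $p+2$ over $k$. If $p$ is odd and $\op{char}k\neq2$, so do non-trivial stably trivial $\Sp_{p-1}$-torsors.
\end{theorem}

Wendt detects these objects by the class of a unimodular row $v$ of length $n+1$,
\[
\cl(v)\in \HH^{2n+1,n+1}(X):=\HH^{2n+1}(X,\Z(n+1))\cong\HH^n_{\op{Nis}}(X,\mathbf{K}^{\op{M}}_{n+1}).
\]
We determine the exact indeterminacy of this class and show that it is a complete invariant, whether or not $n$ is prime. Set
\begin{align*}
\C_n(X)&=\op{coker}\bigl(c_{n+1}\colon \K_1(X)\to \HH^{2n+1,n+1}(X)\bigr),\\
\C^{\Sp}_n(X)&=\op{coker}\bigl(c_{n+1}\colon \K\Sp_1(X)\to \HH^{2n+1,n+1}(X)\bigr)\qquad(n\text{ odd}).
\end{align*}

\begin{theorem}\label{thm:class}
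Let $n\geq2$, let $K$ be a field of characteristic $0$, and let $X=\op{Spec}A$ be a smooth affine $K$-variety with $\dim X+\op{cd}K\leq n+2$.
\begin{enumerate}
\item The map $\cl$ induces a bijection from the set of isomorphism classes of stably free $A$-modules of rank $n$ to $\C_n(X)$.
\item For odd $n$, it induces a bijection from the set of isomorphism classes of stably trivial $\Sp_{n-1}$-torsors on $X$ to $\C^{\Sp}_n(X)$.
\item Both groups are annihilated by $n!$.
\end{enumerate}
\end{theorem}

Here $\op{cd}$ is the Galois cohomological dimension, so both settings of Theorem~\ref{thm:old} are covered. Wendt's argument distinguishes $p-1$ non-free modules of prime rank $p$. Our second result says that, in every rank, (3) is the only constraint on the finite groups which appear.

\begin{theorem}\label{thm:finite}
Let $k$ be an algebraically closed field, $n\geq2$, and $\Gamma$ a finite abelian group annihilated by $n!$. There is a principal open subset $X\subset\A^{n+2}_k$ with $\C_n(X)\cong\Gamma$ which carries $|\Gamma|$ pairwise non-isomorphic stably free modules of rank $n$ and, for odd $n$, as many stably trivial $\Sp_{n-1}$-torsors. In characteristic $0$ there are no others, and $\C^{\Sp}_n(X)\cong\Gamma$ for odd $n$. The same holds for a principal open subset of $\A^{n+1}_{k(T)}$.
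\end{theorem}

The rows defining these modules are explicit, cf.~\eqref{eq:rows}. The construction also shows that Suslin's $n!$-theorem is sharp already in dimension $n+2$, cf.~Corollary~\ref{cor:suslin}. Finally, the groups need not be finite.

\begin{theorem}\label{thm:infinite}
For every $n\geq 2$ there is a smooth affine complex variety $X$ of dimension $n+2$ such that $\C_n(X)$, and for odd $n$ also $\C^{\Sp}_n(X)$, has $\bigoplus_{\mathbb{N}}\Z/n!$ as a direct summand. In particular, $X$ carries infinitely many pairwise non-isomorphic stably free modules of rank $n$. An abelian group embeds in $\C_n(Y)$ for some smooth affine complex $(n+2)$-fold $Y$ if and only if it is countable and annihilated by $n!$.
\end{theorem}

We recall the closest earlier results. On a smooth affine $d$-fold over an algebraically closed field in which $(d-1)!$ is invertible, stably free modules of rank $\geq d-1$ are free, by Suslin \cite{Su} and Fasel--Rao--Swan \cite{FRS}. Symplectic analogues are due to Syed \cite{Sy1,Sy2}. So $d-2$ is the largest rank in which there is something to classify. For rank $2$ on fourfolds, \cite{Sy1} gives a criterion in hermitian K-theory for all stably free modules to be free. Cohomological descriptions of orbit sets in rank $d$ go back to Morel \cite{Mo} and Fasel \cite{Fa}, and cokernels of Chern classes on $\K_1$ appear in Du's enumeration of bundles of rank $d$ and $d-1$ \cite{Du}.

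The proof of Theorem~\ref{thm:class} uses the Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH} and the slice filtration. These show that all higher obstructions live in weights $\geq n+2$. In such weights motivic and \'etale cohomology with finite coefficients agree, and Artin vanishing applies. For the examples we keep two ideas of Mohan Kumar: remove a hypersurface on which cycles have highly divisible degree, and control Chern classes by Riemann--Roch. His recursively defined polynomials are replaced by norms of linear forms along a Galois covering. Cyclic coverings of the line give Theorem~\ref{thm:finite}. Isogenies of an abelian threefold give Theorem~\ref{thm:infinite}, where the source of infinitude is Totaro's theorem \cite{To} on Chow groups modulo primes, which extends work of Schoen and Rosenschon--Srinivas.

\section{Recollection on unimodular rows and motivic homotopy}\label{sec:prelims}

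This section collects the results we quote. We write $[-,-]$ for $\A^1$-homotopy classes of maps, $\bpi_j$ for homotopy sheaves, and $S^{p,q}=S^{p-q}\wedge\mathbb{G}_{\op{m}}^{\wedge q}$.

\subsection{Representability}\label{sec:rep}

Unimodular rows are treated as column vectors when matrices act on them. For $j\geq 3$, let $(G_j,G_j')$ be either $(\SL_j,\SL_{j-1})$ or, for even $j$, $(\Sp_j,\Sp_{j-2})$. The quotient $G_j/G'_j$ is the affine quadric $\Q_{2j-1}\simeq\A^j\setminus\{0\}\simeq S^{2j-1,j}$, and there are $\A^1$-fiber sequences
\[
G_j'\to G_j\to \Q_{2j-1}\to \mathrm{B}G_j'\to \mathrm{B}G_j .
\]
Let $X=\op{Spec}A$ be smooth and affine. By \cite{Mo,AHW}, torsors under these groups on $X$ are classified by homotopy classes of maps to the classifying spaces, and all elements of $[X,G_j]$ and $[X,\Q_{2j-1}]$ are represented by morphisms of schemes.

The $G_j(A)$-orbits of unimodular rows of length $j$ correspond bijectively to the $G_j'$-torsors which become trivial as $G_j$-torsors. In particular, homotopic rows lie in the same orbit. Likewise, the $\GL_j(A)$-orbits correspond to the modules $P$ with $P\oplus A\cong A^j$.

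\subsection{Chern classes}\label{sec:chern}

Let $j\geq2$. The motive of $\A^j\setminus\{0\}$ is $\Z\oplus\Z(j)[2j-1]$. Denote by $\iota$ the generator of $\HH^{2j-1,j}(\A^j\setminus\{0\})\cong\Z$, and put $\cl(v)=v^*\iota$. Looping the Chern class $c_j\colon\Z\times \mathrm{BGL}\to \K(\Z(j),2j)$ gives a homomorphism $c_j\colon\K_1(X)\to\HH^{2j-1,j}(X)$. It vanishes on $\GL_{j-1}(A)$, and passing to the inverse transpose multiplies it by $(-1)^j$. For a suitable sign of $\iota$,
\begin{equation}\label{eq:action}
\cl(gv)=\cl(v)+c_j(g)\qquad\text{for }g\in\GL_j(A).
\end{equation}
For $v=e_1$ this holds because $c_j$ is the transgression of $\iota$ in $\A^j\setminus\{0\}\to\mathrm{BGL}_{j-1}\to\mathrm{BGL}_j$. The general case follows from $\HH^{2j-1,j}(\GL_j\times(\A^j\setminus\{0\}))=\HH^{2j-1,j}(\GL_j)\oplus\Z\iota$. Thus, in any characteristic, the image of $\cl(v)$ in $\C_n(X)$ depends only on the module $\ker v$.

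Let $V$ be a smooth variety of dimension $n+2$, $D\subset V$ a hypersurface and $X=V\setminus D$. Evaluating $c_{n+1}$ on the pointed space $V/X$ gives the Chern class with supports
\[
c^D\colon \mathrm{G}_0(D)\to\CH_1(D).
\]
It is compatible with pullback and with forgetting supports. The boundary maps $\partial\colon\K_1(X)\to\mathrm{G}_0(D)$ and $\partial\colon\HH^{2n+1,n+1}(X)\to\CH_1(D)$ are both induced by $V/X\to\Sigma X_+$, so
\begin{equation}\label{eq:boundary}
\partial\circ c_{n+1}=\pm\, c^D\circ\partial .
\end{equation}
Suppose that $f\colon V\to\A^{n+1}$ has a one-dimensional zero scheme $Z\subset D$. Pulling back from the origin of $\A^{n+1}$ and using Riemann--Roch, we get, with universal signs,
\begin{equation}\label{eq:koszul}
\partial\cl(f|_X)=\pm[Z],\qquad c^D(\mathcal{O}_Z)=\pm\, n!\,[Z].
\end{equation}
In the same way, raising the entries of a row to the powers $a_0,\dots,a_n$ multiplies its class by $a_0\cdots a_n$.

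\subsection{Stabilization and slices}\label{sec:stable}

Let $K$ have characteristic $0$ and finite cohomological dimension; in particular, it is not formally real. Let $\veff$ be the subcategory of motivic spectra generated under colimits and extensions by the $\Sigma^\infty Y_+$ with $Y$ smooth. It consists of the effective spectra which are connective for the homotopy $t$-structure \cite[Proposition 4]{Ba}. Let $O(S^{p,q})$ be the class of pointed spaces generated under colimits and cofiber extensions by the $S^{p,q}\wedge Y_+$. Its members have $\bpi_j=0$ for $j<p-q$, and their suspension spectra lie in $\Sigma^{p,q}\veff$. We need the following facts.

\begin{enumerate}
\item[(F1)] If $\mathscr{Y}\in O(S^{p,q})$ with $p-q\geq2$ and $q\geq2$, then the fiber of $\mathscr{Y}\to\Omega^{2,1}\Sigma^{2,1}\mathscr{Y}$ lies in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$ \cite[Theorem 1]{ABH}.
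\item[(F2)] For $j\geq3$, the map $\iota\colon S^{2j-1,j}\to\K(\Z(j),2j-1)$ induces isomorphisms on rationalized homotopy sheaves \cite[\S5]{AFH}.
\item[(F3)] The slice tower of the sphere spectrum converges: $\op{holim}_q f_q\Sph=0$ \cite[Theorems 4 and 7.3]{Le}. We have $s_0\Sph=\HH\Z$, and $s_q\Sph$ is a finite sum of spectra $\Sigma^{q+i,q}\HH M$ with $i\geq0$ and $M$ a cyclic group \cite[\S2]{RSO}. The spectrum $f_1\Sph$ is rationally trivial, by a theorem of Morel, cf.~\cite[\S16.2]{CD}.
\end{enumerate}

Since $\mathbf{K}^{\op{MW}}_*\to\mathbf{K}^{\op{M}}_*$ is onto, $f_1\Sph$ is connective, and so $f_1\Sph\in\Sigma^{1,1}\veff$. Recall also Morel's formula $\bpi_j(\Omega^{2i,i}\mathscr{Y})=(\bpi_{j+i}\mathscr{Y})_{-i}$, where the contraction $(-)_{-i}$ is an exact functor \cite{Mo}. Applying (F1) to all $\Sigma^{2i,i}\mathscr{Y}$ therefore gives, under the hypotheses of (F1),
\begin{equation}\label{eq:range}
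\bpi_j\mathscr{Y}\cong\bpi_j\Sigma^\infty\mathscr{Y}\qquad\text{for }j<\min(2(p-q)-1,\,p-1).
\end{equation}

\section{Cohomological analysis of unimodular rows}

In this section and the next, $n$, $K$ and $X=\op{Spec}A$ are as in Theorem~\ref{thm:class}. We show here that a row of length $n+1$ is determined up to homotopy by its class.

\subsection{Vanishing in high weight}

For a motivic spectrum $E$, let $E(X)$ be the spectrum of maps from $\Sigma^\infty X_+$ to $E$. A spectrum is called $m$-connective if $\pi_i=0$ for $i<m$.

\begin{lemma}\label{lem:vanish}
Put $c=n+2$ and let $E\in\Sigma^{a,w}\veff$ with $w\geq c$. Then $E(X)/\ell$ is $(a-c)$-connective for every prime $\ell$. Consequently, $\pi_iE(X)$ is uniquely divisible for $i\leq a-n-4$.
\end{lemma}

\begin{proof}
We first treat $E=\Sigma^{a,w}\HH\Z\wedge Y_+$, identifying $\HH\Z$-modules with motives \cite{RO1}. If $Y$ is smooth and projective of dimension $e$, duality gives
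\[
\pi_i(E(X)/\ell)=\HH^{a+2e-i}(X\times Y,\Z/\ell(w+e)).
\]
By the Beilinson--Lichtenbaum theorem \cite{Vo}, $\Z/\ell(w+e)$ is the truncation in degrees $\leq w+e$ of the derived direct image of $\mu_\ell^{\otimes(w+e)}$ on the Zariski site. Affine open subsets of $X\times Y$ have \'etale cohomological dimension at most $c+e\leq w+e$, so the truncation has no effect. Thus the group above is \'etale cohomology. As $X$ has cohomological dimension $\leq c$, the Leray spectral sequence for $X\times Y\to X$ shows that it vanishes if $a+2e-i>c+2e$. This is the claim.

If $Y$ is only smooth, choose a projective compactification with strict normal crossings boundary, and let $Y_I$ be the intersections of boundary components, including $I=\emptyset$. By the Gysin triangles, the motive of $Y$ is an iterated extension of the motives $M(Y_I)(|I|)[|I|]$. So the claim follows from the projective case.

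Next let $E=\Sigma^{a,w}\Sigma^\infty Y_+$. This spectrum is dualizable, since we are in characteristic $0$ \cite{RO1}. Hence (F3) gives $E=\op{holim}_q(\Sph/f_q\Sph)\wedge E$. By (F3) and the case already proved, the layer $(s_q\Sph\wedge E)(X)/\ell$ is $(a+q-c)$-connective. So the limit $E(X)/\ell$ is $(a-c)$-connective.

Finally, the spectra $E$ for which $E(X)/\ell$ is $(a-c)$-connective are closed under colimits and extensions, because $\Sigma^\infty X_+$ is compact.
\end{proof}

\subsection{Homotopy classes of rows}

Let $\eta_{\op{top}}\in\pi_{1,0}\Sph$ be the simplicial Hopf map.

\begin{proposition}\label{prop:hopf}
The map $\cl\colon[X,\Q_{2n+1}]\to\HH^{2n+1,n+1}(X)$ is bijective. If $n\geq3$, the stable class of every map $X_+\to S^{2n+1,n+1}$ is annihilated by $\eta_{\op{top}}$.
\end{proposition}

\begin{proof}
The fiber of $\Sigma^{2n+1,n+1}\Sph\to\Sigma^{2n+1,n+1}\HH\Z$ is $E'=\Sigma^{2n+1,n+1}f_1\Sph$. It lies in $\Sigma^{2n+2,n+2}\veff$ and is rationally trivial. By Lemma~\ref{lem:vanish}, $\pi_iE'(X)=0$ for $i\leq n-2$. The cases $i=0,-1$ identify the stable classes of maps $X_+\to S^{2n+1,n+1}$ with $\HH^{2n+1,n+1}(X)$. Moreover, $\eta_{\op{top}}$ lifts to $f_1\Sph$ because $\pi_{1,0}\HH\Z=0$. Its product with a stable class thus comes from $\pi_1E'(X)$, which is zero for $n\geq3$.

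It remains to compare stable and unstable classes. Put $\mathscr{Q}_i=\Omega^{2i,i}\Sigma^{2i,i}S^{2n+1,n+1}$. These spaces are simply connected, and it suffices to show that each map $[X,\mathscr{Q}_i]\to[X,\mathscr{Q}_{i+1}]$ is bijective.

Put $m=n+i$ and let $\mathscr{F}$ be the fiber of $S^{2m+1,m+1}\to\Omega^{2,1}S^{2m+3,m+2}$. The fiber of $\mathscr{Q}_i\to\mathscr{Q}_{i+1}$ is $\Omega^{2i,i}\mathscr{F}$; denote its homotopy sheaves by $\mathbf{A}_j$. They are torsion by (F2), since $\Omega^{2,1}\K(\Z(m+2),2m+3)=\K(\Z(m+1),2m+1)$. By (F1) we have $\mathscr{F}\in O(S^{4m+1,2m+2})$. Hence $\Omega^{2i,i}\mathscr{F}$ is simply connected, and
\[
E:=\Sigma^{-2i,-i}\Sigma^\infty\mathscr{F}\in\Sigma^{4n+1+2i,\,2n+2+i}\veff .
\]
By \eqref{eq:range}, the homotopy sheaves of $\mathscr{F}$ are stable in degrees $<4m-3$. Since $n+2<4n-3$, we get $\mathbf{A}_j=\bpi_jE$ for $j\leq n+2$.

Lemma~\ref{lem:vanish} applies to every affine scheme $U$ \'etale over $X$. It shows that $\pi_jE(U)$ is uniquely divisible for $j\leq3n-3$, and in particular for $j\leq n+1$. For such $j$, the restriction of $\mathbf{A}_j$ to the small Nisnevich site of $X$ is both torsion and uniquely divisible, hence zero. As $\dim X\leq n+2$, the descent spectral sequence now gives
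\[
\HH^{n+2}_{\op{Nis}}(X,\mathbf{A}_{n+2})\cong\pi_0E(X).
\]
The left side is torsion and the right side is uniquely divisible, so both vanish. Thus $\HH^j_{\op{Nis}}(X,\mathbf{A}_j)$ and $\HH^{j+1}_{\op{Nis}}(X,\mathbf{A}_j)$ vanish for all $j$. Obstruction theory in the Moore--Postnikov tower, cf.~\cite[Appendix B]{Mo}, shows that lifts along $\mathscr{Q}_i\to\mathscr{Q}_{i+1}$ exist and are unique up to homotopy.
\end{proof}

\section{Stably free modules and symplectic torsors: classification}

We now pass from homotopy classes to orbits, treating the linear and the symplectic groups together.

\subsection{Orbits}

\begin{lemma}\label{lem:suslin}
There is a morphism $s_j\colon\Q_{2j-1}\to G_j$ with $c_i(s_j)=0$ for $2\leq i<j$ and $c_j(s_j)=d_j\iota$. Here $d_j=(j-1)!$ for $\SL_j$, and $d_j=2(j-1)!$ for $\Sp_j$.
\end{lemma}

\begin{proof}
The first condition is automatic, as $\HH^{2i-1,i}(\Q_{2j-1})=0$ for $2\leq i<j$. For $\SL_j$, take Suslin's completion of the row $(x_1,x_2,x_3^2,\dots,x_j^{j-1})$ \cite{Su}. For even $j$, the block sum of this matrix and its inverse transpose is a map to $\Sp_{2j}$ with $c_j=2(j-1)!\,\iota$. The quotient $\Sp_{2j}/\Sp_j$ is $j$-connected, and the cohomology of $\Q_{2j-1}$ with strictly $\A^1$-invariant coefficients vanishes in degrees $\geq j$. So this map can be deformed into $\Sp_j$.
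\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}, (1) and (2)]
Let $j\geq n+2$. By Lemma~\ref{lem:vanish} for $\Sigma^{2j-1,j}\HH\Z$, the group $\HH^{2j-1,j}(X)$ is divisible. Proposition~\ref{prop:hopf} applies with $j-1$ in place of $n$. So for every row $v$ of length $j$ there is $u\colon X\to\Q_{2j-1}$ with $d_j\cl(u)=\cl(v)$. By \eqref{eq:action}, the row $s_j(u)^{-1}v$ has class zero and is therefore homotopic to $e_1$. This has two consequences.

First, $G_j(A)$ acts transitively on rows of length $j$. By descending induction, every stably free module of rank $n$, and every stably trivial $\Sp_{n-1}$-torsor, comes from a row of length $n+1$.

Second, take $v=ge_1$ with $g\in G_j(A)$. Then $s_j(u)^{-1}g$ is homotopic to an element of $G_j'(A)$, and $c_{n+1}(s_j(u))=0$. Hence $c_{n+1}(G_j(A))=c_{n+1}(G'_j(A))$. As $c_{n+1}$ vanishes on units, induction gives
\[
c_{n+1}(\SL_{n+1}(A))=c_{n+1}(\K_1(X)),\qquad c_{n+1}(\Sp_{n+1}(A))=c_{n+1}(\K\Sp_1(X)),
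\]
the latter for odd $n$.

The maps in (1) and (2) are now well defined by \eqref{eq:action}, and surjective by Proposition~\ref{prop:hopf}. If rows $v,w$ have the same image in the relevant cokernel, then $\cl(v)=\cl(gw)$ for some $g\in G_{n+1}(A)$. By Proposition~\ref{prop:hopf}, $v$ and $gw$ are homotopic, so $v$ and $w$ lie in the same $G_{n+1}(A)$-orbit.
\end{proof}

\subsection{The exponent}

\begin{proof}[Proof of Theorem~\ref{thm:class}, (3)]
Let $s\colon\Q_{2n+1}\to\SL_{n+1}$ be as in Lemma~\ref{lem:suslin}. Every cohomology class has the form $\cl(u)$, and $n!\cl(u)=c_{n+1}(s(u))$. This settles the linear case. For odd $n$, we show that $s(u)\in\K_1(X)$ comes from $\K\Sp_1(X)$.

Let $\KQ$ be the $(8,4)$-periodic hermitian K-theory spectrum, so that $\Sigma^{4,2}\KQ$ represents symplectic K-theory. There is a cofiber sequence
\[
\Sigma^{1,1}\KQ\xrightarrow{\eta}\KQ\to\KGL\xrightarrow{\delta}\Sigma^{2,1}\KQ
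\]
in which the second map is the forgetful map and $\delta$ is the hyperbolic map up to Bott periodicity \cite{RO3}. View $s$ as a map $\sigma\colon S^{2n+2,n+1}\to\Sigma^{4,2}\KGL$. The obstruction to lifting $s(u)$ is $\delta\sigma\circ\Sigma u$, where $\delta\sigma\in\pi_{2n-4,n-2}\KQ$. This group is $\op{GW}^1_0(K)=0$ for $n\equiv1\bmod4$, and $\pi_{2,1}\KQ=\op{GW}^3_0(K)\cong\Z/2$ for $n\equiv3\bmod4$, cf.~\cite{FRS}.

The non-zero element of $\pi_{2,1}\KQ$ is $\eta\,\eta_{\op{top}}$. Indeed, the kernel of $\eta$ on $\pi_{1,0}\KQ=\K_1\mathrm{O}(K)$ consists of hyperbolic classes. These have determinant $1$, whereas $\eta_{\op{top}}$ maps to $-1\in\K_1(K)$. So $\delta\sigma$ is a multiple of $\eta_{\op{top}}$ in both cases, and the obstruction vanishes by Proposition~\ref{prop:hopf}.
\end{proof}

\begin{remark}
For $n\equiv 3\bmod 4$, the symplectic $n!$-theorem over general rings needs the exponent $2\cdot n!$, cf.~\cite{Sy2}. The extra factor $2$ disappears in our range of dimensions.
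\end{remark}

\section{Complements of norm hypersurfaces}\label{sec:norm}

In this section, $k$ is algebraically closed of any characteristic and $n\geq2$. We construct varieties $X$ for which $\C_n(X)$ has a large quotient. Put
\[
N=(n!)^2\,(n+1)!.
\]

\subsection{Geometric setup}\label{sec:setup}

Let $B$ be a smooth affine $k$-variety of dimension $e+1$, where $0\leq e\leq n$, and put $r=n+1-e$. Let $\pi\colon\tilde B\to B$ be a connected \'etale Galois covering with group $G$, where $|G|\geq r$. Let $\theta$ be a unit on $\tilde B$ such that $g\theta-g'\theta$ is a unit for all $g\neq g'$ in $G$. Any Galois extension of $k(B)$ of degree $\geq r$, with a non-zero primitive element, provides such data after shrinking $B$.

We identify a point $x\in\A^r$ with the polynomial $x(t)=x_0+x_1t+\dots+x_{r-1}t^{r-1}$ and define
\[
F=\prod_{g\in G}x(g\theta)\in\mathcal{O}(B)[x_0,\dots,x_{r-1}].
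\]
Let $V=B\times\A^r$, $D=\{F=0\}$ and $X=V\setminus D$. Then $X$ is smooth and affine of dimension $n+2$. Let $\bar D$ be the hypersurface defined by the form $F$ in $\bar V=B\times\PP^r\supset V$, and let $p\colon\bar V\to B$ be the projection.

For $S\subset G$ with $1\leq|S|\leq r-1$, let $G_S$ be the stabilizer of $S$ under left translation. It acts freely on $S$, so $|G_S|\leq n$. Put $B_S=\tilde B/G_S$, with projection $\pi_S\colon B_S\to B$. The monic polynomial $q_S(t)=\prod_{g\in S}(t-g\theta)$ has coefficients in $\mathcal{O}(B_S)$. Its multiples of degree $<r$ form a trivial subbundle
\[
L_S\subset B_S\times\A^r,\qquad L_S\cong B_S\times\A^{r-|S|},
\]
with closure $\bar L_S\subset B_S\times\PP^r$. The natural map $\bar L_S\to\bar D$ is finite.

\begin{lemma}\label{lem:strata}
The scheme $\bar D\setminus(B\times0)$ is a finite disjoint union of locally closed subvarieties, each of which is the isomorphic image of an open subset of some $\bar L_S$. Consequently, $\mathrm{G}_0(D)$ and $\CH_1(D)$ are generated by the images of the corresponding groups of $B\times 0$ and of the $L_S$.
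\end{lemma}

\begin{proof}
Pull back to $\tilde B$. Away from $\tilde B\times0$, the polynomial $x(t)$ is non-zero, so $S=\{g\mid x(g\theta)=0\}$ has at most $r-1$ elements. Stratify by $S$. The stratum of $S$ is open in the pullback of $\bar L_S$, and $G$ permutes the strata with stabilizers $G_S$. Taking the quotient by the free action of $G$ gives the first assertion. The second follows from the localization sequences.
\end{proof}

\subsection{A trace map}

Let $\Lambda$ be the quotient of $\CH_1(B)=\CH^e(B)$ by its torsion subgroup. We regard it as a subgroup of $\CH_1(B)\otimes\mathbb{Q}$.

\begin{proposition}\label{prop:trace}
Assume that
\begin{enumerate}
\item[(a)] $\pi_*$ maps $\CH_1(\tilde B)$ into $N\Lambda$, and
\item[(b)] $\op{ch}_e(\beta)\in\Lambda$ for all $\beta\in\K_0(B)$.
\end{enumerate}
Then there is a homomorphism $\tr\colon\CH_1(D)\to\Lambda/n!$ such that $\tr\circ c^D=0$ and $\tr(z\times0)=z$ for $z\in\CH_1(B)$. The map $\tr\circ\partial$ induces a surjection $\C_n(X)\to\Lambda/n!$.
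\end{proposition}

\begin{proof}
For $z\in\CH_1(B_S)$, the class $|G_S|\,\pi_{S*}z$ is a pushforward from $\tilde B$. Since $|G_S|$ divides $n!$ and $\Lambda$ is torsion-free, (a) implies
\begin{equation}\label{eq:norms}
\pi_{S*}z\in (N/n!)\,\Lambda .
\end{equation}
By Lemma~\ref{lem:strata}, every curve in $\bar D\setminus D$ is the birational image of a curve in some $\bar L_S$. So $p_*\colon\CH_1(\bar D)\to\Lambda/n!$ vanishes on such curves and factors through $\CH_1(D)$. This defines $\tr$.

Let $y\in\mathrm{G}_0(D)$. By Lemma~\ref{lem:strata}, it extends to a class $\bar y\in\mathrm{G}_0(\bar D)$ whose image in $\K_0(\bar V)$ has the form
\[
\gamma=i_*\beta+\sum_S(\pi_S\times\op{id})_*\gamma_S,\qquad\beta\in\K_0(B),\quad\gamma_S\in\K_0(B_S\times\PP^r),
\]
where $i$ is the inclusion of $B\times0$. The class $c^{\bar D}(\bar y)$ restricts to $c^D(y)$ and pushes forward to $c_{n+1}(\gamma)$. Hence $\tr c^D(y)$ is the reduction of $p_*c_{n+1}(\gamma)\in\Lambda$, and this element can be computed with rational coefficients.

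The class $(n+1)!\,c_{n+1}$ is an integral polynomial in the Newton classes $\nu_j=j!\op{ch}_j$, which are integral and additive. By Riemann--Roch, the $\nu_j$ commute rationally with pushforward along the \'etale maps $\pi_S\times\op{id}$. Expand the polynomial using the above expression for $\gamma$. By the projection formula, every term which involves some $\gamma_S$ is the pushforward of an integral $1$-cycle on $B_S\times\PP^r$. So \eqref{eq:norms} gives
\[
p_*c_{n+1}(\gamma)-p_*c_{n+1}(i_*\beta)\in\frac{N}{n!\,(n+1)!}\,\Lambda=n!\,\Lambda .
\]
Let $h$ be the hyperplane class. Then $\op{ch}(i_*\beta)=\op{ch}(\beta)h^r$, and all products of components of this class vanish because $h^{r+1}=0$. Therefore $p_*c_{n+1}(i_*\beta)=(-1)^nn!\op{ch}_e(\beta)$, which lies in $n!\,\Lambda$ by (b). This proves $\tr\circ c^D=0$.

By \eqref{eq:boundary}, $\tr\circ\partial$ factors through $\C_n(X)$. It is onto because each cycle $z\times0$ is rationally trivial on $V$, and hence lies in the image of $\partial$.
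\end{proof}

\section{Stably free modules: finite groups}\label{sec:finite}

We apply Section~\ref{sec:norm} with $e=0$, with $B$ open in $\A^1_k=\op{Spec}k[T]$, and with $G$ cyclic of order $N$. Such coverings exist in every characteristic, by Kummer and Artin--Schreier--Witt theory. If $N$ is invertible in $k$, one can take $B=\mathbb{G}_{\op{m}}$ and $\theta^N=T$, so that $F$ is the resultant of $t^N-T$ and $x_0+\dots+x_nt^n$. Here $\Lambda=\Z$, and conditions (a) and (b) clearly hold.

\subsection{The coordinate row}

The row $(x_0,\dots,x_n)$ is unimodular on $X$. By \eqref{eq:koszul}, its class maps to a generator of $\Z/n!$ under $\tr\circ\partial$.

\begin{corollary}\label{cor:suslin}
On the principal open subset $X\subset\A^{n+2}_k$, the row $(x_0^{a_0},\dots,x_n^{a_n})$ can be completed to an invertible matrix if and only if $n!$ divides $a_0\cdots a_n$.
\end{corollary}

\begin{proof}
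Sufficiency is Suslin's theorem \cite{Su}. Necessity follows from \eqref{eq:action} and Proposition~\ref{prop:trace}.
\end{proof}

The classical example for necessity is the quadric of dimension $2n+1$, cf.~\cite{ST}.

For later use, note that $\CH_1(L_S)$ is either $0$ or $\CH_0(B_S)$. It is divisible, because $B_S$ is a smooth affine curve over $k$. By Lemma~\ref{lem:strata}, $\CH_1(D)/n!$ is therefore generated by $[B\times0]$, and $\tr$ identifies it with $\Z/n!$. It follows that
\begin{equation}\label{eq:linear}
c^D(\mathrm{G}_0(D))\subset n!\,\CH_1(D).
\end{equation}

\subsection{Prescribing the group}

Write $\Gamma=\bigoplus_{i=1}^s\Z/m_i$ with $s\geq1$ and $m_i\mid n!$. Put $\lambda=\op{lcm}(1,\dots,n)$, and let $H_i\subset G$ be the subgroup of order $m_i\lambda$. Choose primitive elements $\theta_i$ of $k(\tilde B)^{H_i}$ over $k(B)$ with distinct minimal polynomials $P_i$. Shrink $B$ so that the $P_i$ have coefficients in $\mathcal{O}(B)$ and $P=P_1\cdots P_s$ has invertible discriminant. Consider the finite flat map
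\[
\varphi\colon V\to V,\qquad(b,x_0,x_1,\dots,x_n)\mapsto(b,P(x_0),x_1,\dots,x_n),
\]
and put $D'=\varphi^{-1}(D)$ and $X'=V\setminus D'$. The preimage of $B\times0$ is the disjoint union of the curves
\[
Z_i=\{P_i(x_0)=x_1=\dots=x_n=0\}\cong\tilde B/H_i .
\]

Let $L'_S\subset B_S\times\A^{n+1}$ be the preimage of $L_S$. Writing points of $L_S$ as $q_S(t)y(t)$, we see that $L'_S$ is given by the single equation $P(x_0)=q_S(0)y_0$ in the variables $x_0,y_0,\dots,y_{n-|S|}$. Since $q_S(0)$ is a unit, $y_0$ can be eliminated. So again
\[
L_S'\cong B_S\times\A^{n+1-|S|}.
\]
The stratification of Lemma~\ref{lem:strata} pulls back to $D'$. Hence $\mathrm{G}_0(D')$ and $\CH_1(D')$ are generated by classes from the $Z_i$ and the $L'_S$.

\begin{lemma}\label{lem:chow}
Taking the coefficients of $Z_1,\dots,Z_s$ in a cycle defines an isomorphism $\CH_1(D')/n!\cong\bigoplus_i\Z/m_i$.
\end{lemma}

\begin{proof}
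Every surface in $D'$ is the birational image of a surface in some $L'_S$. So every rationally trivial $1$-cycle is a sum of pushforwards of cycles on the $L'_S$. If a curve in $L'_S$ maps onto $Z_i$, its function field contains the compositum of the Galois extensions $k(B_S)$ and $k(Z_i)$ of $k(B)$. This compositum has degree $m_i\lambda/|H_i\cap G_S|$ over $k(Z_i)$. That degree is divisible by $m_i$, since $|H_i\cap G_S|\leq n$. Thus the coefficient of $Z_i$ is well defined modulo $m_i$.

The groups $\CH_1(L'_S)$ are divisible, so the $[Z_i]$ generate $\CH_1(D')/n!$. It remains to show that $m_i[Z_i]=0$. For $1\leq q\leq n$, let $S\subset H_i$ be the subgroup of order $q$. Then $G_S=S$, and $(\theta_i,0,\dots,0)$ is a section of $L'_S\to B_S$. Its image is rationally trivial, because the fibers are affine spaces of positive dimension. Pushing forward gives $(m_i\lambda/q)[Z_i]=0$. The greatest common divisor of the numbers $m_i\lambda/q$ is $m_i$.
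\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We show that $X'$ has the required properties. Since $V$ is $\A^1$-equivalent to the curve $B$ and $n\geq2$, the groups $\HH^{2n+1,n+1}(V)$ and $\CH^{n+1}(V)$ vanish. So $\partial\colon\HH^{2n+1,n+1}(X')\to\CH_1(D')$ is an isomorphism. Since $\K_0(V)=\Z$, the map $\partial\colon\K_1(X')\to\mathrm{G}_0(D')$ is onto. By \eqref{eq:boundary}, $c^{D'}$ is additive and has cokernel $\C_n(X')$.

We claim that the image of $c^{D'}$ lies in $n!\,\CH_1(D')$. The group $\K_0(L'_S)=\K_0(B_S)$ is pulled back from $L_S$. By flat base change, its image in $\mathrm{G}_0(D')$ lies in $\varphi^*\mathrm{G}_0(D)$, where the claim follows from \eqref{eq:linear}. The group $\K_0(Z_i)$ is generated by the divisible group $\op{Pic}(Z_i)$ and by $\mathcal{O}_{Z_i}$, for which the claim follows from \eqref{eq:koszul}.

Conversely, the image of $c^{D'}$ contains $n!\,\CH_1(D')$. Indeed, for an integral curve $Z\subset D'$, the class $c^{D'}(\mathcal{O}_Z)$ comes from the Chern class with supports in $Z$, which is a multiple of $[Z]$. The multiple is computed at the generic point of $Z$, where \eqref{eq:koszul} shows that it is $\pm n!$. So Lemma~\ref{lem:chow} gives $\C_n(X')\cong\Gamma$.

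By \eqref{eq:koszul}, the unimodular rows
\begin{equation}\label{eq:rows}
\bigl(P_1(x_0)^{a_1}\cdots P_s(x_0)^{a_s},\,x_1,\dots,x_n\bigr),\qquad0\leq a_i<m_i,
\end{equation}
have classes $\pm\sum a_i[Z_i]$, and these run through $\Gamma$. So their kernels are pairwise non-isomorphic. For odd $n$, the rows lie a fortiori in distinct symplectic orbits.

In characteristic $0$, the list of modules is complete by Theorem~\ref{thm:class}. For odd $n$, part (3) of that theorem gives surjections
\[
\HH^{2n+1,n+1}(X')/n!\to\C_n^{\Sp}(X')\to\C_n(X').
\]
We have just seen that the composite is bijective. So $\C_n^{\Sp}(X')\cong\Gamma$, and the list of torsors is complete as well.

The computation of $\C_n(X')$ holds, with the same generators, for every smaller open subset of $B$. Passing to the colimit gives the same group for the generic fiber of $X'\to B$, a principal open subset of $\A^{n+1}_{k(T)}$. As $\op{cd}k(T)=1$, the remaining assertions follow as before.
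\end{proof}

\section{Stably free modules: infinite groups}

We now take $k=\mathbb{C}$ and $e=2$, so that $r=n-1$. Let $J$ be a very general principally polarized abelian threefold. By \cite[Theorem 3.1]{To}, $\CH_1(J)/\ell$ is infinite for every prime $\ell$.

\begin{lemma}\label{lem:lattice}
Let $B\subset J$ be a non-empty open subset and $\Lambda=\CH_1(B)/\mathrm{torsion}$. Then $\Lambda/n!$ surjects onto $\bigoplus_{\mathbb{N}}\Z/n!$.
\end{lemma}

\begin{proof}
If $Z$ is a complex scheme of finite type and dimension $\leq2$, then $\CH_1(Z)/\ell$ is finite. Indeed, after removing finitely many curves and points we may assume that $Z$ is a smooth surface, and then $\op{Pic}(Z)/\ell$ embeds in $\HH^2_{\text{\'et}}(Z,\mu_\ell)$. Taking $Z=J\setminus B$, we see that $\CH_1(B)/\ell$ is infinite.

By Merkurjev--Suslin \cite{MS}, the $\ell$-torsion of $\CH^2(B)$ is a subquotient of $\HH^3_{\text{\'et}}(B,\mu_\ell^{\otimes2})$, hence finite. So the torsion subgroup of $\CH_1(B)$ is finite modulo $\ell$, and $\Lambda/\ell$ is infinite. As $\Lambda$ is torsion-free, $\Lambda/\ell^a$ is a free $\Z/\ell^a$-module of infinite rank for all $\ell$ and $a\geq1$.
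\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let $\pi\colon\tilde B\to B$ be the restriction of the multiplication map $[N^4]\colon J\to J$ over an affine open subset $B$. We choose $B$ so small that $\theta$ exists as in Section~\ref{sec:setup}, and that the N\'eron--Severi group of $J$ is generated by components of $J\setminus B$.

Then $\op{Pic}(B)$ is a quotient of $\op{Pic}^0(J)$, hence divisible. So $\op{ch}_2=c_1^2/2-c_2$ takes values in $\Lambda$, which is condition (b) of Proposition~\ref{prop:trace}. By Beauville's decomposition \cite{Be}, $\CH_1(J)\otimes\mathbb{Q}$ is a sum of eigenspaces of $[N]_*$ with eigenvalues among $N,N^2,N^3,N^4$. Thus $\prod_{i=1}^4([N]_*-N^i)=0$ on $\CH_1(J)$ modulo torsion, and $[N^4]_*=[N]_*^4$ is divisible by $N$ there. Since $\CH_1(J)\to\CH_1(\tilde B)$ is onto, (a) follows.

Proposition~\ref{prop:trace} and Lemma~\ref{lem:lattice} now give a surjection $\C_n(X)\to\bigoplus_{\mathbb{N}}\Z/n!$. For odd $n$, we compose it with $\C_n^{\Sp}(X)\to\C_n(X)$. These surjections split, because their sources are $\Z/n!$-modules and their target is free.

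A countable abelian group annihilated by $n!$ is a direct sum of cyclic groups, so it embeds in $\bigoplus_{\mathbb{N}}\Z/n!$. Conversely, for any smooth affine complex $(n+2)$-fold $Y$, the group $\C_n(Y)$ is annihilated by $n!$. It is therefore a subquotient of $\HH^{2n+1}(Y,\Z/n!\,(n+1))$. By rigidity \cite{RO2}, the latter group can be computed over a countable algebraically closed field of definition of $Y$, where Bloch's cycle complex is countable.
\end{proof}

\begin{remark}
For $n=2$ the variety is simply $B\times\mathbb{G}_{\op{m}}$. We do not know exactly which infinite groups are isomorphic to some $\C_n(Y)$. We have also not proved Theorem~\ref{thm:class} in positive characteristic, where Theorem~\ref{thm:finite} gives only a lower bound for the number of modules.
\end{remark}

\section{Symplectic torsors with free linear stabilization}

The symplectic torsors of \cite{We}, and those constructed above, are detected by the associated stably free modules of rank $n$. This does not always happen, so the two classifications in Theorem~\ref{thm:class} really differ.

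\begin{proposition}
Let $k$ be algebraically closed of characteristic $0$, and let $n\geq3$ be odd. There is a smooth affine $k$-variety of dimension $n+2$ with a non-trivial stably trivial $\Sp_{n-1}$-torsor whose associated $\SL_n$-torsor is trivial.
\end{proposition}

\begin{proof}
Take $B$ and $F$ as in Section~\ref{sec:finite}, and let $U=\{F\neq0\}\subset B\times\PP^n$. This is an affine variety of dimension $n+1$. Its complement is $\bar D\setminus D$. By Lemma~\ref{lem:strata} and \eqref{eq:norms}, the degree over $B$ gives a homomorphism $\deg\colon\CH^n(U)\to\Z/4$ with $\deg h^n=1$. The group $\K_0(U)$ is generated by the classes $\mathcal{O}(i)$.

Let $Y=U\times\mathbb{G}_{\op{m}}\subset U\times\A^1$, and let $\partial$ denote the boundary maps along $U\times0$. The Koszul resolution of a line bundle $L$ on $U\times0$ shows that its $(j+1)$-st Chern class with supports is $(-c_1(L))^j$. So if $\alpha\in\K_1(Y)$ has $\partial\alpha=\sum a_i[\mathcal{O}(i)]$, then
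\[
\partial c_{j+1}(\alpha)=\pm\Bigl(\sum_i a_i\,i^j\Bigr)h^j\in\CH^j(U).
\]
A symplectic matrix is conjugate to its inverse transpose, so $2c_3(\alpha)=0$ if $\alpha$ is symplectic. Multiplying $\partial c_3(\alpha)$ by $h^{n-2}$ and applying $\deg$ shows that $\sum a_ii^2$ is even. Hence $\deg\partial c_{n+1}(\alpha)=\pm\sum a_ii^n$ is even for all symplectic $\alpha$.

On the other hand, this number is odd for a class $\alpha$ with $\partial\alpha=[\mathcal{O}(1)]$. For such $\alpha$, the class $c_{n+1}(\alpha)$ is a non-zero element of the kernel of $\C_n^{\Sp}(Y)\to\C_n(Y)$. Theorem~\ref{thm:class} turns it into the required torsor.
\end{proof}

\end{document}
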